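\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\eps{\varepsilon}\def\dif{\mathrm d}\def\1{\mathbf 1}
\def\<{\langle}\def\>{\rangle}
\def\bn{\mathbf n}\def\bt{\mathbf t}
\def\sa{\mathsf a}\def\sfb{\mathsf b}\def\sfs{\mathsf s}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cV{\mathcal V}
\def\cN{\mathcal N}\def\cU{\mathcal U}\def\cL{\mathcal L}
\def\uin{u^{\rm in}}\def\oin{\omega^{\rm in}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}

\title[Random vortex method with no-slip walls]{Quantitative convergence of Chorin's random vortex method with no-slip walls}
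\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the random vortex method, with vortices created at the wall from the computed slip, converges to the two-dimensional Navier--Stokes equations with the no-slip condition. The domain is any smooth bounded or exterior domain, the time horizon is arbitrary, and the flow may be started impulsively. With time step $k$ the velocity error is of order $\sqrt k$, and this order is sharp. In terms of the number $N$ of vortices, every rate $N^{-1/2+\kappa}$ is attained. The proof combines Duhamel's formula for the empirical measure, martingale inequalities in Hilbert spaces, and boundary estimates for a discrete Stokes semigroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1973 Chorin \cite{Ch73} proposed to compute viscous flow past a body with a cloud of vortices. The vortices follow the flow, perform random walks, and are created at the wall so as to cancel the slip. Without walls, convergence of the method has been known since the 1980s \cite{MP,Go,Lo}. With a no-slip wall, which is the situation the method was designed for, it has to our knowledge remained open.

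Let $D\subset\R^2$ be a bounded or exterior domain with compact smooth boundary $\Gamma$. Write $x^\perp=(-x_2,x_1)$, let $\bn$ be the outer normal of $D$, and put $\bt=\bn^\perp$. We study
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla P=\nu\Delta u,\qquad \Div u=0,\qquad u|_\Gamma=0,\qquad u(0)=\uin,
\end{equation}
with $\nu>0$ and a constant velocity $u_\infty$ at infinity. If $D$ is bounded we put $u_\infty=0$. The vorticity is $\omega=\curl u$, and $K(x)=x^\perp/(2\pi|x|^2)$ is the Biot--Savart kernel.

The method has a time step $k$, a wall mesh $h$, a blob radius $\eps$ and a vortex strength $1/N$. Fix a radial probability density $\phi\in C_c^\infty(\R^2)$ and let $\phi_\eps=\eps^{-2}\phi(\cdot/\eps)$. Cut $\Gamma$ into arcs $\Gamma_j$ with lengths in $[h/2,h]$ and midpoints $z_j$.

To start, cut the plane into squares of area $1/N$ and let $\oin=\1_D\curl\uin$. For each square $B$ and each sign with $\int_B\oin_\pm>0$, place a vortex of strength $\pm\int_B\oin_\pm$ at an independent random point with density proportional to $\1_B\oin_\pm$. Call the resulting signed atomic measure $\mu_0'$, and put $w_0'=\uin+K*(\mu_0'-\oin)$. Then repeat the following for $n=0,1,\dots$

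\begin{itemize}
\item[(a)] \emph{Impermeability.} Put $v_n=w_n'-\nabla p_n$ in $D$, where $p_n$ is harmonic, $\nabla p_n\in L^2(D)$, and $\partial_\bn p_n=w_n'\cdot\bn$ on $\Gamma$. The slip is $\sigma_n=v_n\cdot\bt$.
\item[(b)] \emph{Removal and creation.} Remove the vortices outside $D$. With $q_{n,j}=-\int_{\Gamma_j}\sigma_n$, create at each $z_j$ exactly $\lceil N|q_{n,j}|\rceil$ equal vortices of total strength $q_{n,j}$. Denote by $\cV_n$ the set of vortices now present, by $\gamma_i$ their strengths and by $X_n^i$ their positions.
\item[(c)] \emph{Transport.} With independent standard Gaussian vectors $\xi_n^i$, put
\begin{equation}\label{RVM}
\begin{gathered}
\mu_n=\sum_{i\in\cV_n}\gamma_i\delta_{X_n^i},\qquad b_n=u_\infty+\phi_\eps*K*\mu_n,\\
X_{n+1}^i=X_n^i+k\,b_n(X_n^i)+\sqrt{2\nu k}\,\xi_{n+1}^i.
\end{gathered}
\end{equation}
Finally let $\mu_{n+1}'=\sum_{i\in\cV_n}\gamma_i\delta_{X_{n+1}^i}$ and $w_{n+1}'=u_\infty+K*\mu_{n+1}'$.
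\end{itemize}

Almost surely $\mu_n'$ has no atom on $\Gamma$, so every step is well defined. The scheme is given no information on the wall vorticity of the solution or on its flux.

\subsection{Main results}

Our standing hypothesis is the following.

\smallskip
\noindent$(\mathbf H)$ We have $\uin-u_\infty\in H^1(D)$, $\Div\uin=0$, and $\uin\cdot\bn=0$ on $\Gamma$. The vorticity $\oin$ is bounded and has bounded support. For some $\theta>0$ and $\beta\in[\frac38,\frac12)$,
\[
N\asymp k^{-1-\theta},\qquad h\asymp k^{\frac12+\theta},\qquad \eps\asymp k^{\beta}.
\]

The datum need not be small and need not satisfy the no-slip condition. Let $u$ be the unique global Leray solution of \eqref{NS}, extended by zero outside $D$, and let $t_n=nk$. The first theorem gives the convergence, and the second shows that its order is exact.

\begin{theorem}\label{T1}
Assume $(\mathbf H)$ and let $T,p,\kappa>0$. There is a constant $C$ such that for all small $k$, with probability at least $1-Ck^p$, the following bounds hold for all $1\le n\le T/k$:
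\begin{align}
\|b_n-u(t_n)\|_{L^2(D)}+\|\mu_n-\omega(t_n)\|_{H^{-3}(\R^2)}&\le C\,t_n^{-5/12}\sqrt k,\label{main1}\\
\|b_n-u(t_n)\|_{L^\infty(D)}&\le C\,t_n^{-1/2}k^{\frac12-\beta},\label{main2}\\
\#\cV_n&\le N^{1+\kappa}.\label{main3}
\end{align}
\end{theorem}

\begin{theorem}\label{T2}
Let $D$ be the unit disc, $\nu=1$, and $\uin=c_0\mathrm J_1(\alpha|x|)x^\perp/|x|$. Here $\alpha$ is the first positive zero of the Bessel function $\mathrm J_1$, and $c_0$ makes $\|\uin\|_{L^2(D)}=1$. Let the parameters be as in $(\mathbf H)$ and let $T,p>0$. There are $c,C>0$ such that for all small $k$ and $n=\lfloor T/k\rfloor$,
\[
\P\big(\|b_n-u(t_n)\|_{L^2(D)}\ge c\sqrt k\big)\ge1-Ck^p.
\]
\end{theorem}

\begin{remark}
i) We have $\sqrt k\asymp N^{-1/(2+2\theta)}$, and $\theta$ is arbitrary. By \eqref{main3}, the rate in the actual number of vortices can be made arbitrarily close to the Monte Carlo exponent $1/2$.

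ii) Steps (a)--(c) are those of \cite{Ch73}, with the bound on the strengths introduced in \cite{Ch78}. We have made four choices of implementation. The Neumann problem is solved exactly. The slip of the point vortices is integrated over each arc. It is computed before the removal, so that circulation entering an obstacle returns to the fluid. The blobs are smooth and somewhat wider than a random step, whereas \cite{Ch73} ties their radius to $h$.

iii) The constants depend on $\nu$ and $T$. We do not treat the inviscid limit, three dimensions, or the variants that reflect vortices or use Prandtl's equations near the wall.
\end{remark}

\begin{example}
Take $D=\{|x|>1\}$, $u_\infty=(1,0)$ and $\uin=\nabla(x_1+x_1/|x|^2)$. This is the impulsively started cylinder computed in \cite{Ch73}. Here $\oin=0$, so every vortex is created at the wall. Theorem \ref{T1} applies at every Reynolds number.
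\end{example}

\subsection{Related works and our contribution}

In the absence of walls, the random vortex method was analysed by Marchioro and Pulvirenti \cite{MP}, Goodman \cite{Go} and Long \cite{Lo}. Propagation of chaos without blobs is proved in \cite{FHM,JW}.

With walls, one line of work discards the particles. Chorin, Hughes, McCracken and Marsden \cite{CHMM} wrote the algorithm as a product formula. Benfatto and Pulvirenti \cite{BP} proved that this formula converges in the half-plane, and Ying \cite{Yi} studied convex domains. A second line keeps the particles and simplifies the equation. Hald \cite{Ha} proved convergence for a one-dimensional model with creation, and Puckett \cite{Pu} studied the vortex sheet method for Prandtl's equations.

The closest results are those of Jourdain and M\'el\'eard \cite{JM} and of Grotto, Luongo and Maurelli \cite{GLM}. They prove convergence of interacting vortices created at the boundary of a planar domain. There the flux of vorticity is a prescribed function, and the limit solves the corresponding Neumann problem. The no-slip condition requires the flux to be computed from the particles, which feeds their sampling error back into the system. Theorem \ref{T1} controls this feedback. We know of no earlier convergence theorem for such a particle system, even without a rate, although our knowledge of the preprints of 2026 is incomplete.

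We take our strategy from Song, Hao and Ye \cite{SHY}, who approximate density dependent SDEs with stable noise. They write the error of the mollified empirical measure by Duhamel's formula, estimate its martingale part in a Hilbert space, and absorb the nonlinear part by a Gronwall inequality of Volterra type. This semigroup approach goes back to Flandoli, Leimbach and Olivera \cite{FLO}. It was applied to vortices in \cite{FOS,GLM}, and \cite{CRT,GOPR} are recent developments.

The linear part of our scheme alternates the heat flow with an orthogonal projection. Its convergence, without a rate, is a case of Kato's product formula \cite{Ka}. The order $\sqrt k$ is familiar from discretely killed diffusions \cite{Gob}. What we add are the boundary estimates of Lemmas \ref{Lsemi} and \ref{Ldip} and their use to control the creation of vortices.

\subsection{Proof outline for main results}

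We apply Duhamel's formula to the velocity of the empirical measure. The sheet created in step (b) is the vorticity that appears on $\Gamma$ when $v_n$ is extended by zero. Apart from transport, noise and the lumping of the sheet, one step is therefore $Q=\Pi e^{\nu k\Delta}$. Here the heat flow acts in the whole plane and $\Pi$ is the Helmholtz projection of $D$. The error $e_n$ takes the form
\[
e_n=\sum_{l\le n}Q^{n-l}r_l+\sum_{l\le n}Q^{n-l}\Pi\Xi_l,
\]
with residuals $r_l$ and martingale increments $\Xi_l$. The first sum is handled by smoothing estimates for $Q$ and Gronwall's inequality.

The second sum depends on the number of vortices. That number depends on the slip, and the slip depends on the second sum. Two facts let us close this loop. A random step taken far from the wall produces little slip at all later times (Lemma \ref{Ldip}). A vortex born at the wall spends few steps near it (Lemma \ref{Lwalk}). Together they show that the noise adds to the squared slip only a fraction of about $h/\sqrt k$ of its size, and this fraction tends to zero.

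For Theorem \ref{T2}, rotational symmetry removes the leading nonlinear error. We then show that $Q$ damps the datum too slowly.

\medskip
\noindent{\bf Structure of the paper.}
Section \ref{S2} collects the deterministic estimates and a bound for killed random walks. Theorem \ref{T1} is proved in Section \ref{S3}, and Theorem \ref{T2} in Section \ref{S4}.

\medskip
\noindent{\bf Notations.}
After rescaling time and velocity, we take $\nu=1$. The step $k$ is small, and time indices lie in $[0,T/k]$. We put $\delta=\sqrt k$ and $\tau_n=(n+1)k$, so that
\[
h\asymp\delta^{1+2\theta},\qquad N^{-1}\asymp h\delta,\qquad \delta\lesssim\delta\tau_n^{-1/2}=(n+1)^{-1/2}.
\]
Implicit constants do not depend on $k$ or on the time indices. The norm of $L^q(\R^2)$ is $\|\cdot\|_q$, with $\|\cdot\|=\|\cdot\|_2$, and that of $L^2(\Gamma)$ is $\|\cdot\|_\Gamma$. Fields on $D$ are extended by zero. We write $K_x=K(\cdot-x)$, $\ell=\log(1/\delta)$ and
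\[
d(x)=1\wedge\operatorname{dist}(x,\Gamma),\qquad W(x)=\frac{\delta}{\delta+d(x)}.
\]
Note that $W(x+y)\le(1+|y|/\delta)W(x)$. For a random variable $Z$ and a number $a$, the notation $Z\prec a$ means that $\|Z\|_{L^p(\P)}\le C_{p,\kappa}\delta^{-\kappa}a$ for all $p<\infty$ and $\kappa>0$.

\section{Preliminaries}\label{S2}

\subsection{Helmholtz projection and traces}

Let $H\subset L^2(\R^2)$ be the space of divergence-free fields that vanish outside $D$. Let $\Pi$ be the orthogonal projection onto $H$, that is, restriction to $D$ followed by the Helmholtz projection. We use three classical facts.

First, $\Pi$ is bounded on $L^q$ for $1<q<\infty$ \cite[Section III.1]{Ga}. Second, the Stokes operator $A$ has domain $H\cap H^2(D)\cap H_0^1(D)$, and $\|z\|_{H^2(D)}\lesssim\|Az\|+\|z\|$ \cite[Section III.2]{So}. Third, let $F$ be divergence free in the plane, let $p$ be harmonic in $D$ with $\partial_\bn p=F\cdot\bn$ and $\nabla p\in L^2(D)$, and put $\Sigma F=(F-\nabla p)\cdot\bt$ on $\Gamma$. The map $\partial_\bn p\mapsto\partial_\bt p$ is a pseudodifferential operator of order zero \cite[Section 7.11]{Ta}, so
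\begin{equation}\label{Sigma}
\|\Sigma F\|_{L^q(\Gamma)}\lesssim_q\|F\|_{L^q(\Gamma)},\qquad 1<q<\infty.
\end{equation}

If $F\in L^2(\R^2)$ is divergence free, then $\Pi F=\1_D(F-\nabla p)$. Extend $p$ to the plane with $\|\nabla p\|\lesssim\|\nabla p\|_{L^2(D)}$. Since $\int_D|\nabla p|^2=-\int_{D^c}F\cdot\nabla p$, we get
\begin{equation}\label{out}
\|F-\Pi F\|\lesssim\|F\|_{L^2(D^c)}.
\end{equation}
If $\mu$ is a compactly supported measure of total mass zero, then $K*\mu\in L^q$ for $1<q<2$, and
\begin{equation}\label{pair}
\<K*\mu,\nabla^\perp\Psi\>=-\int\Psi\,\dif\mu\qquad\text{whenever }\nabla\Psi\in H^1(\R^2).
\end{equation}

Put $S^s=e^{sk\Delta}$, $S=S^1$, $J=(1-k\Delta)^{-1}$ and $Q=\Pi S$. On $H$ the operator $Q$ is self-adjoint, and $0\le Q\le1$. Test fields will be measured by
\[
[f]^2=k^{-1}\<(1-S)f,f\>,\qquad \sa(f)=\|f\|+[f],\qquad \sfb(f)=\sup_{0<s\le1}s^{1/2}\|S^sf\|_\Gamma.
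\]
By Plancherel's theorem, for $0<s\le1$ and $j\ge0$,
\begin{equation}\label{Pl}
\begin{gathered}
[f]\le\|\nabla f\|,\qquad [f]\le\delta^{-1}\|f\|,\qquad\|S^sf-f\|\le\delta[f],\\
\delta^j\|\nabla^{j+1}S^sf\|\lesssim s^{-(j+1)/2}[f].
\end{gathered}
\end{equation}
The trace inequality in $D^c$ gives $\|F\|_\Gamma^2\lesssim\delta^{-1}\|F\|_{L^2(D^c)}^2+\delta\|\nabla F\|^2$. For $f\in H$ we have $S^sf=S^sf-f$ on $D^c$. Hence
\begin{equation}\label{tr1}
\sfb(f)\lesssim\delta^{1/2}[f],\qquad f\in H.
\end{equation}
For arbitrary $F$, the same inequality gives
\begin{equation}\label{tr2}
\|SF\|_\Gamma\lesssim\delta^{-1/2}\|S^{1/2}F\|\lesssim\delta^{-1/2}\|JF\|,\qquad \|JF\|_\Gamma\lesssim\delta^{-1/2}\|F\|.
\end{equation}

\subsection{The Navier--Stokes solution}

The next lemma records the initial layer caused by the slip of $\uin$.

\begin{lemma}\label{LNS}
For $0<t\le2T$ and $2\le r\le12/5$,
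\begin{gather}
\|\nabla u(t)\|\lesssim t^{-1/4},\qquad\|\partial_tu(t)\|+\|\nabla u(t)\|_{H^1(D)}\lesssim t^{-3/4},\label{u1}\\
\|u(t)\|_\infty+\|\nabla u(t)\|_r\lesssim t^{-1/3},\qquad\|\phi_\eps*u(t)-u(t)\|\lesssim\delta\,t^{-5/12}.\label{u2}
\end{gather}
\end{lemma}

\begin{proof}
Choose a smooth divergence-free $u_*$ that vanishes near $D^c$ and equals $u_\infty$ outside a ball. Then $y=u-u_*$ belongs to $L^\infty_tH\cap L^2_tH_0^1$ on bounded time intervals.

Fix a small $t$. In the layer of width $\sqrt t$ along $\Gamma$, the field $y(0)$ has $L^2$ norm $O(t^{1/4})$. Its stream function, minus its boundary value, has $L^2$ norm $O(t^{3/4})$ there. Cutting off this function in the layer gives $\bar y\in H\cap H_0^1(D)$ with
\[
\|y(0)-\bar y\|\lesssim t^{1/4},\qquad\|\nabla\bar y\|\lesssim t^{-1/4}.
\]
By Ladyzhenskaya's inequality, the energy estimate for $z(s)=y(s)-\bar y$ reads
\[
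\tfrac{\dif}{\dif s}\|z\|^2+\|\nabla z\|^2\lesssim t^{-1/2}(1+\|z\|^2).
\]
Thus $Y=1+\|\nabla y\|^2$ satisfies $\int_0^tY\lesssim t^{1/2}$.

Testing the equation with $Ay$, and its time derivative with $\partial_ty$, gives the usual two-dimensional inequalities (see \cite[Section III.3]{Te})
\[
Y'+c\|\partial_ty\|^2\lesssim Y^2,\qquad(\|\partial_ty\|^2)'\lesssim Y\|\partial_ty\|^2,\qquad\|y\|_{H^2(D)}\lesssim\|\partial_ty\|+Y.
\]
We apply Gronwall's inequality and average over the starting time in $[t/2,t]$. This gives first $Y(t)+\int_{t/2}^t\|\partial_ty\|^2\lesssim t^{-1/2}$, and then $\|\partial_ty(t)\|^2\lesssim t^{-3/2}$. So \eqref{u1} holds.

The first bound in \eqref{u2} follows by interpolation and Sobolev embedding. Extension by zero is bounded on $H^{1/3}$, and $\phi$ is even. Hence $\|\phi_\eps*u-u\|\lesssim\eps^{4/3}\|\nabla u\|_{H^{1/3}(D)}\lesssim\eps^{4/3}t^{-5/12}$. Finally $\eps^{4/3}\lesssim\delta$ because $\beta\ge3/8$.
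\end{proof}

\subsection{Killed random walks}

Let $X_m=x+\sqrt2\,\delta(\xi_1+\dots+\xi_m)$, and let $\mathcal A_m$ be the event that $X_1,\dots,X_m\in D$. For $m\ge1$, the variable $d(X_m)$ has a density bounded by $C/(\delta\sqrt m)$ on a fixed interval $(0,c)$. Consequently
\begin{equation}\label{SW}
\sup_xS^mW(x)\lesssim\ell\,(m+1)^{-1/2}.
\end{equation}

\begin{lemma}\label{Lwalk}
For $x\in\Gamma$ we have $\P(\mathcal A_m)\lesssim(m+1)^{-1/2}$ and $\E[W(X_m);\mathcal A_m]\lesssim\ell\,(m+1)^{-1}$.
\end{lemma}

\begin{proof}
Let $B(z,R)\subset D^c$ touch $\Gamma$ at $x$, with $R$ independent of $x$. Use the inequality $|y+y'|\le|y|+y'\cdot y/|y|+|y'|^2/(2|y|)$ with $y=X_{j-1}-z$. On $\mathcal A_m$ it gives $0<|X_j-z|-R\le\sqrt2\,\delta Y_j$ for $1\le j\le m$, where
\[
Y_j=\sum_{i\le j}\Big(\xi_i\cdot\frac{X_{i-1}-z}{|X_{i-1}-z|}+\frac{\delta}{R}|\xi_i|^2\Big).
\]
By rotational invariance, $Y$ has independent and identically distributed increments. Separating the event $\sum_{i\le j}|\xi_i|^2>4j$, we find $\P(Y_j>0)\le\frac12+C\delta\sqrt j+e^{-cj}$. The Sparre Andersen identity \cite[Section XII.7]{Fe} states that
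\[
\sum_{j\ge0}s^j\,\P(Y_1>0,\dots,Y_j>0)=\exp\sum_{j\ge1}\frac{s^j}{j}\P(Y_j>0).
\]
Take $m\ge1$ and $s=1-1/(2m)$. The left side is at least $\frac m2\P(\mathcal A_m)$. The right side is $O(\sqrt m)$, since $\delta\sqrt m\le\sqrt T$. This proves the first bound. The second follows from the Markov property at time $\lfloor m/2\rfloor$ and \eqref{SW}.
\end{proof}

\subsection{Semigroup estimates}

\begin{lemma}\label{Lcons}
Let $z$ vanish on $\Gamma$, and suppose that $z$ or $z-u_\infty$ lies in $H^2(D)$. Put $m_z=\|\nabla z\|^{1/2}\|\nabla z\|_{H^1(D)}^{1/2}$. Then $\sfb(z)\lesssim\delta m_z$, and for $f\in H$,
\[
|\<k^{-1}(S-1)z-\1_D\Delta z,f\>|\lesssim\delta\|\nabla z\|_{H^1(D)}[f]+m_z\,\sfb(f).
\]
\end{lemma}

\begin{proof}
Take a Sobolev extension of $\nabla z|_D$ to $H^1(\R^2)$. By the trace inequality, its $L^2$ norm on every translate of $\Gamma$ is $O(m_z)$. Since $z|_\Gamma=0$, it follows that $\|z(\cdot-y)\|_\Gamma\lesssim|y|m_z$. Averaging over Gaussian $y$ proves the first claim.

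The Laplacian of the zero extension of $z$ is $\1_D\Delta z-\partial_\bn z\,\delta_\Gamma$. So the pairing in the second claim equals
\[
\int_0^1\Big(\<\1_D\Delta z,S^sf-f\>-\int_\Gamma\partial_\bn z\cdot S^sf\Big)\dif s,
\]
and we conclude by \eqref{Pl} and the definition of $\sfb$.
\end{proof}

\begin{lemma}[Boundary smoothing]\label{Lsemi}
For $f\in H$,
\begin{equation}\label{semi}
\sa(Q^mf)\lesssim\tau_m^{-1/2}\|f\|,\qquad\sfb(Q^mf)\lesssim\delta\,\tau_m^{-3/4}\|f\|.
\end{equation}
If $g\in H$ satisfies $|\<g,f\>|\le a\,\sa(f)+a'\,\sfb(f)$ for all $f\in H$, then
\begin{equation}\label{semi2}
\|Q^mg\|\lesssim a\,\tau_m^{-1/2}+a'\delta\,\tau_m^{-3/4},\qquad
\|SQ^mg\|_\Gamma\lesssim a\,\delta\,\tau_m^{-5/4}+a'\delta^2\tau_m^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $A_k=k^{-1}(1-Q)$, so that $[f]^2=\<A_kf,f\>$ on $H$. Let $\|f\|=1$ and $\lambda=1/\tau_m$. Since $x^m(1-x)\le1/(m+1)$ on $[0,1]$, the spectral theorem gives the first bound in \eqref{semi}. It also shows that $F=(\lambda+A_k)Q^mf$ has norm at most $2\lambda$.

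We compare $Q^mf$ with $z=(\lambda+A)^{-1}F$. We have $\|\nabla z\|\lesssim\lambda^{1/2}$ and $\|z\|_{H^2(D)}\lesssim\lambda$, so $m_z\lesssim\lambda^{3/4}$. The difference $y=Q^mf-z$ solves $(\lambda+A_k)y=(A-A_k)z$. Lemma \ref{Lcons}, \eqref{tr1} and $\lambda\le\delta^{-2}$ give
\[
[y]^2\le\<(A-A_k)z,y\>\lesssim(\delta\lambda+\delta^{1/2}\lambda^{3/4})[y]\lesssim\delta^{1/2}\lambda^{3/4}[y].
\]
Hence $\sfb(Q^mf)\le\sfb(y)+\sfb(z)\lesssim\delta^{1/2}[y]+\delta m_z\lesssim\delta\lambda^{3/4}$.

The first bound in \eqref{semi2} follows from \eqref{semi} by duality. For the second, write $Q^m=Q^{\lfloor m/2\rfloor}Q^{\lceil m/2\rceil}$ and combine the first with \eqref{semi}.
\end{proof}

Moving one vortex changes the velocity by a dipole. The next lemma follows the effect of this dipole in time.

\begin{lemma}[Dipole estimate]\label{Ldip}
Let $\zeta=\Pi(K_x-K_{x'})$ and $\Lambda=1+|x-x'|/\delta$. For $2<q<\infty$,
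\begin{equation}\label{dip}
\|JQ^m\zeta\|\lesssim_q\Lambda\,(m+1)^{-\frac12+\frac1q},\qquad
\|SQ^m\zeta\|_\Gamma^2\lesssim\frac{\Lambda^3\,W(x)}{\delta\,(m+1)}.
\end{equation}
\end{lemma}

\begin{proof}
By subdividing the segment $[x,x']$, we may assume $|x-x'|\le\delta$. Scaling gives $\|\zeta\|_{q'}\lesssim\delta^{1-2/q}$, where $q'$ is conjugate to $q$. Young's inequality then gives $\|J\zeta\|\lesssim1$. For $m\ge1$ and $f\in H$ of norm one, the Gagliardo--Nirenberg inequality, \eqref{Pl} and \eqref{semi} give
\[
|\<Q^m\zeta,f\>|\le\|\zeta\|_{q'}\|SQ^{m-1}f\|_q\lesssim\big(\delta\,[Q^{m-1}f]\big)^{1-2/q}\lesssim m^{-\frac12+\frac1q}.
\]
This proves the first bound.

Take $q=4$, split $Q^m$ into two halves and use \eqref{semi}; if $m=0$, use \eqref{tr2} instead. We obtain $\|SQ^m\zeta\|_\Gamma^2\lesssim\delta^{-1}(m+1)^{-2}$. With $L=d(x)/\delta$, this proves the second bound when $L\le10(m+1)$.

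Suppose that $L>10(m+1)$. It suffices to show
\begin{equation}\label{far}
\|SQ^m\zeta\|_\Gamma\lesssim\delta^{-1/2}L^{-1}.
\end{equation}
Write $K_x-K_{x'}=\nabla^\perp\psi$ with $\psi=\frac1{2\pi}\log(|\cdot-x|/|\cdot-x'|)$. Let $\chi$ be a standard cutoff that equals one on $B(x,d(x)/4)$ and is supported in $B(x,d(x)/2)$. Then $F=\nabla^\perp(\chi\psi)$ satisfies
\[
\|\nabla^\perp\psi-F\|\lesssim L^{-1},\qquad\|F\|_1\lesssim\delta L.
\]
By \eqref{tr2}, the part $\Pi(\nabla^\perp\psi-F)$ of $\zeta$ obeys \eqref{far}. If $x\notin D$, then $\Pi F=0$ and we are done.

If $x\in D$, then $\Pi F=F$. For $1\le j\le m+1\le L$, the Gaussian decay of the heat kernel gives
\[
\|S^jF\|_{L^2(D^c)}+\delta^{1/2}\|S^jF\|_\Gamma\lesssim Le^{-cL}.
\]
Since $Q^mF-S^mF=\sum_{j=1}^mQ^{m-j}(\Pi-1)S^jF$, it follows from \eqref{out} that $\|Q^mF-S^mF\|\lesssim L^2e^{-cL}$. Therefore $\|SQ^mF\|_\Gamma\lesssim\delta^{-1/2}L^2e^{-cL}$, and \eqref{far} follows.
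\end{proof}

\section{Convergence of the empirical measure: Proof of Theorem \ref{T1}}\label{S3}

We derive the equation for the error, bound its residual, count the vortices, and estimate the martingale terms. An induction in time then combines these bounds.

\subsection{The error equation}

Put $w_n=u_\infty+K*\mu_n$, so that $b_n=\phi_\eps*w_n$. The zero extension of $v_n$ is divergence free, and
\[
\curl v_n=\1_D\mu_n'-\sigma_n\delta_\Gamma.
\]
Inductively, $v_n-u_\infty$ is square integrable near infinity. So this measure has total mass zero, as do $\mu_n$ and $\mu_{n+1}'$, and $v_n=u_\infty+K*\curl v_n$.

For $\sigma\in L^1(\Gamma)$, let $g_\sigma$ be the primitive along $\Gamma$ of $\sigma\delta_\Gamma-\sum_j(\int_{\Gamma_j}\sigma)\delta_{z_j}$ that vanishes at the ends of the arcs. We measure the slip by the Hilbert seminorm
\[
\sfs(\sigma)^2=h^{-1}\sum_j\Big(\int_{\Gamma_j}\sigma\Big)^2+h^{-2}\|g_\sigma\|_\Gamma^2,\qquad s_n=\sfs(\sigma_n).
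\]
Since $|g_\sigma|\le\int_{\Gamma_j}|\sigma|$ on $\Gamma_j$, H\"older's inequality gives
\begin{equation}\label{sq}
\sfs(\sigma)\lesssim h^{\frac12-\frac1q}\|\sigma\|_{L^q(\Gamma)},\qquad1<q\le2.
\end{equation}
The lumping error $\lambda_n=w_n-v_n$ has vorticity $\partial_\bt g_{\sigma_n}$. By \eqref{pair} and \eqref{tr2}, for divergence-free $\varphi\in H^1(\R^2)$,
\begin{equation}\label{lump}
|\<\lambda_n,\varphi\>|\le hs_n\|\varphi\|_\Gamma,\qquad\|J\lambda_n\|\lesssim\delta^{-1/2}hs_n,\qquad\|S\lambda_n\|_\Gamma\lesssim\delta^{-1}hs_n.
\end{equation}

To avoid the singular time $t=0$, we compare step $n$ with $u_n=u(\tau_n)$ and $\omega_n=\curl u_n$. Set
\[
e_n=v_n-u_n,\qquad\cU_n=w_n-u_n=e_n+\lambda_n,\qquad E_n=\|J\cU_n\|,\qquad E_{-1}=0.
\]
Let $\cF_n$ be generated by the initial positions and the $\xi_l^i$ with $l\le n$, and let $\cF_{-1}$ be trivial. Then $\E w_0'=\uin$, and
\[
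\E[w_{n+1}'|\cF_n]=Sw_n+S\cN_n,\qquad\cN_n=K*\big((\mathrm{id}+kb_n)_\#\mu_n-\mu_n\big).
\]
Put $\Xi_n=w_n'-\E[w_n'|\cF_{n-1}]$. Since $e_n=\Pi(w_n'-u_n)$, we obtain Duhamel's formula
\begin{equation}\label{Duh}
e_n=\sum_{l=0}^nQ^{n-l}r_l+\sum_{l=0}^nQ^{n-l}\Pi\Xi_l,
\end{equation}
where
\[
r_0=\uin-u(k),\qquad r_{n+1}=\Pi\big(Su_n-u_{n+1}+S\lambda_n+S\cN_n\big).
\]
The slip is given by
\begin{equation}\label{slip}
\sigma_0=\uin\cdot\bt+\Sigma\Xi_0,\qquad\sigma_{n+1}=\Sigma S(u_n+e_n+\lambda_n+\cN_n)+\Sigma\Xi_{n+1}.
\end{equation}

Because $\beta<1/2$, we can fix $r\in(2,12/5]$ and then an arbitrarily small $\eta>0$ such that
\begin{equation}\label{eta}
4\beta(1-1/r)\le1-2\eta,\qquad\eta\le\min(\theta/2,1/3).
\end{equation}
Let $\cG_{-1}$ be the sure event, and define $\cG_n\in\cF_n$ by
\[
\cG_n=\big\{E_l\le\delta^{1-\eta}\tau_l^{-1/4}\text{ and }s_l\le\delta^{-\eta}(l+1)^{-1/2}\text{ for all }l\le n\big\}.
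\]
Write $b_n=\phi_\eps*u_n+b_n'$, where $b_n'=\phi_\eps*\cU_n=((1-k\Delta)\phi_\eps)*J\cU_n$. On $\cG_n$, Young's inequality and \eqref{eta} give, for $0\le j\le3$,
\begin{equation}\label{b1}
\delta^j\big(\|\nabla^jb_n'\|_\infty+\|\nabla^{j+1}b_n'\|_r\big)\lesssim\eps^{-2+2/r}E_n\lesssim\delta^\eta\tau_n^{-1/4}.
\end{equation}
Together with \eqref{u2}, this yields
\begin{equation}\label{b2}
\delta^j\big(\|\nabla^jb_n\|_\infty+\|\nabla^{j+1}b_n\|_r\big)\lesssim\tau_n^{-1/3}.
\end{equation}
In particular $k\|\nabla^jb_n\|_\infty\lesssim\delta^{4/3-j}$.

\subsection{The residual}

\begin{lemma}\label{Lres}
On $\cG_{l-1}$, for all $f\in H$,
\begin{equation}\label{res}
|\<r_l,f\>|\lesssim k\big(\delta\tau_l^{-3/4}+\tau_l^{-1/3}E_{l-1}\big)\sa(f)+k\tau_l^{-1/2}\,\sfb(f),
\end{equation}
and consequently
\begin{equation}\label{res2}
\|SQ^mr_l\|_\Gamma\lesssim(l+1)^{-1/2}(m+1)^{-5/4}.
\end{equation}
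On $\cG_n$ we also have $\|S\cN_n\|_\Gamma\lesssim(n+1)^{-1/2}$.
\end{lemma}

\begin{proof}
Put $a_n=\delta\tau_n^{-3/4}+\tau_n^{-1/3}E_n$. Since $\tau_n\ge\delta^2$ and $\eta\le1/3$, on $\cG_n$ we have
\begin{equation}\label{an}
\delta^{1/2}a_n\lesssim(n+1)^{-1/2}.
\end{equation}

\emph{Step 1: transport.} Work on $\cG_n$. Let $f\in L^2(\R^2)$ be divergence free, let $\varphi$ be $Sf$ or $S^{1/2}f$, and write $\varphi=\nabla^\perp\Psi$. By \eqref{pair},
\begin{equation}\label{Nform}
\<\cN_n,\varphi\>=-k\int b_n\cdot Y\,\dif\mu_n,\qquad Y(x)=\int_0^1\nabla\Psi\big(x+skb_n(x)\big)\dif s.
\end{equation}
By \eqref{b2}, the maps $\mathrm{id}+skb_n$ are diffeomorphisms with Jacobian at least $1/2$. Their derivatives of order $j=1,2,3$ are $O(\delta^{1-j})$. So \eqref{Pl} gives
\[
\delta^j\|\nabla^jY\|_{H^1}\lesssim\sa(f)\quad(j\le2),\qquad\|Y-\nabla\Psi\|\lesssim\delta\,\sa(f).
\]

Insert $\mu_n=\omega_n+\curl\cU_n$ in \eqref{Nform}. In the Leibniz rule we put $b_n$ in $L^\infty$ and its derivatives in $L^r$, and we use $H^1\subset L^{2r/(r-2)}$. This gives
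\begin{equation}\label{Leib}
|\<\curl\cU_n,b_n\cdot Y\>|\le E_n\|(1-k\Delta)\nabla(b_n\cdot Y)\|\lesssim\tau_n^{-1/3}E_n\,\sa(f).
\end{equation}
Moreover $\|b_n-u_n\|\lesssim E_n+\delta\tau_n^{-5/12}$. By Lemma \ref{LNS},
\[
\Big|\int\omega_n(b_n\cdot Y-u_n\cdot\nabla\Psi)\Big|\lesssim\big(\|\omega_n\|_r\|b_n-u_n\|+\delta\|\omega_n\|\,\|u_n\|_\infty\big)\sa(f)\lesssim a_n\,\sa(f).
\]
The identity $u\cdot\nabla u=\omega u^\perp+\frac12\nabla|u|^2$ shows that $\int\omega_nu_n\cdot\nabla\Psi=\<u_n\cdot\nabla u_n,\varphi\>$. Hence
\begin{equation}\label{Nest}
|\<\cN_n+k\,u_n\cdot\nabla u_n,\varphi\>|\lesssim k\,a_n\,\sa(f).
\end{equation}

Now take $\varphi=S^{1/2}f$. Since $\sa(f)\lesssim\delta^{-1}\|f\|$ and $\|u_n\cdot\nabla u_n\|\lesssim\tau_n^{-7/12}$, we get $\|S^{1/2}\cN_n\|\lesssim\delta a_n$. The last claim of the lemma follows from \eqref{tr2} and \eqref{an}.

\emph{Step 2: consistency.} For $f\in H$ define
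\[
\cL_t(f)=\<k^{-1}(S-1)u(t),f\>-\<u\cdot\nabla u(t),Sf\>.
\]
The equation \eqref{NS}, Lemmas \ref{LNS} and \ref{Lcons}, and \eqref{Pl} give
\begin{equation}\label{c1}
|\<\partial_tu(t),f\>-\cL_t(f)|\lesssim\delta t^{-3/4}\sa(f)+t^{-1/2}\sfb(f).
\end{equation}
Write $u\cdot\nabla u=\Div(u\otimes u-u_\infty\otimes u_\infty)$. By \eqref{Pl} and Ladyzhenskaya's inequality, $|\cL_t(f)|\lesssim t^{-1/4}\sa(f)$. Integrating over $(0,k)$ proves \eqref{res} for $l=0$.

For $t\in[\tau_n,\tau_{n+1}]$, \eqref{u1} and interpolation give $\|u(t)-u_n\|\lesssim k\tau_n^{-3/4}$ and $\|\nabla(u(t)-u_n)\|\lesssim\delta\tau_n^{-3/4}$. Since $\delta\|u(t)\|_\infty\lesssim1$, it follows that
\[
|\cL_t(f)-\cL_{\tau_n}(f)|\lesssim\delta\tau_n^{-3/4}\sa(f).
\]
By definition,
\[
\<r_{n+1},f\>=\int_{\tau_n}^{\tau_{n+1}}\big(\cL_{\tau_n}(f)-\<\partial_tu,f\>\big)\dif t+\<\cN_n+k\,u_n\cdot\nabla u_n,Sf\>+\<\lambda_n,Sf\>.
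\]
On $\cG_n$ we have $hs_n\lesssim k\tau_n^{-1/2}$. So \eqref{c1}, \eqref{Nest} and \eqref{lump} prove \eqref{res} for $l=n+1$. Finally, \eqref{res2} follows from \eqref{res}, \eqref{semi2} and \eqref{an}.
\end{proof}

\subsection{The number of vortices}

Let $\cV_{-1}$ be the set of initial vortices, and let $X_{-1}^i$ be the centre of the square of vortex $i$.

\begin{lemma}\label{Lcount}
For $n\ge-1$,
\[
\1_{\cG_n}\#\cV_n\prec\delta^{-\eta}N,\qquad\1_{\cG_n}\sum_{i\in\cV_n}W(X_n^i)\prec\delta^{-\eta}N(n+2)^{-1/2}.
\]
\end{lemma}

\begin{proof}
There are $O(N)$ initial vortices. Their squares $B_i$ have diameter at most $\delta$ and lie in a fixed ball $B_*$. Like $W$, the function $S^mW$ changes by at most a factor two over a distance $\delta$. Also $W\le\delta+W\1_{\{d<1\}}$, and the last term has integral $O(\delta\ell)$. Hence, for all $m\ge0$,
\begin{equation}\label{init}
\sum_{i\in\cV_{-1}}\sup_{B_i}S^mW\lesssim N\int_{B_*}S^mW\lesssim N\delta\ell.
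\end{equation}
This settles the case $n=-1$.

Let $n\ge0$. On $\cG_l$, the number of vortices born at step $l$ is at most
\[
Ch^{-1}+N\sum_j|q_{l,j}|\lesssim h^{-1}+Ns_l\lesssim\delta^{-\eta}N(l+1)^{-1/2}.
\]
We reserve this many labels for step $l$, each with its own Gaussian sequence. For a label $i$, put $Z_i=\1_{\cG_n}\1_{\{i\in\cV_n\}}W(X_n^i)\in[0,1]$. Put $\pi_i=C\ell(n-l+1)^{-1}$ if $i$ belongs to step $l$, and $\pi_i=\sup_{B_i}S^nW$ if $i$ is initial.

Fix a set $I$ of at most $p$ labels. By the Cameron--Martin formula, there is a probability $\tilde\P$ under which the variables
\[
\tilde\xi_{l+1}^i=\xi_{l+1}^i+\sqrt{k/2}\;\1_{\cG_l}\1_{\{i\in\cV_l\}}b_l(X_l^i),\qquad i\in I,
\]
are, conditionally on $\cF_l$, independent standard Gaussians. By \eqref{b2}, the sum of the squared shifts is at most $C_p\sum_lk\tau_l^{-2/3}\le C_p'$. So all moments of $\dif\P/\dif\tilde\P$ are bounded uniformly in $k$ and $I$.

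On $\cG_n$, each vortex $i\in I$ follows, while it is present, the walk with steps $\sqrt2\,\delta\tilde\xi^i$ from its birthplace. A birthplace at step $l$ is $\cF_l$-measurable. We may therefore integrate out these walks one at a time, starting with the youngest. Lemma \ref{Lwalk} gives $\tilde\E\prod_{I}Z_i\le\prod_I\pi_i$. By H\"older's inequality,
\[
\E\prod_{i\in I}Z_i\le C_{p,\kappa}\prod_{i\in I}\pi_i^{1-\kappa}.
\]
Expand $(\sum_iZ_i)^p$, and use $Z_i\le1$ and $\pi_i\gtrsim\delta^2$. With \eqref{init} we obtain
\[
\sum_iZ_i\prec1+\sum_i\pi_i\lesssim N\delta\ell+\delta^{-\eta}N\ell\sum_{l=0}^n\frac{(l+1)^{-1/2}}{n-l+1}\lesssim\ell^2\delta^{-\eta}N(n+1)^{-1/2}.
\]

For the total number, replace $W$ by $1$. Then $\pi_i=C(n-l+1)^{-1/2}$ for labels of step $l$, and $\pi_i=1$ for initial labels. Their sum is $O(\delta^{-\eta}N)$.
\end{proof}

\subsection{The martingale terms}

We use two inequalities for martingale differences $D_i$ in a Hilbert space, valid for $p\ge2$. Burkholder's inequality \cite{Bu} is $\E|\sum D_i|^p\le C_p\E(\sum|D_i|^2)^{p/2}$. For independent $D_i$, Rosenthal's inequality \cite{Pi} is
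\[
\E\Big|\sum D_i\Big|^p\le C_p\Big(\sum\E|D_i|^2\Big)^{p/2}+C_p\sum\E|D_i|^p.
\]

\begin{lemma}\label{Lmart}
Let $M_n=\sum_{l=0}^n\1_{\cG_{l-1}}Q^{n-l}\Pi\Xi_l$. Then
\[
\|JM_n\|^2\prec\delta^{2+3\eta},\qquad\|SM_n\|_\Gamma^2+\1_{\cG_{n-1}}\sfs(\Sigma\Xi_n)^2\prec\delta^{3\eta}(n+1)^{-1}.
\]
\end{lemma}

\begin{proof}
Put $V=\delta^{-\eta}h(n+1)^{-1/2}$. By \eqref{eta}, $\delta^{-\eta}N^{-1}\lesssim\delta^{2+3\eta}$ and $V\lesssim\delta^{3\eta}(n+1)^{-1}$.

\emph{Step 1: accumulated noise.} We have
\[
\Pi\Xi_l=\sum_{i\in\cV_{l-1}}\gamma_i\big(\zeta_l^i-\E[\zeta_l^i|\cF_{l-1}]\big),\qquad\zeta_l^i=\Pi\big(K_{X_l^i}-K_{X_{l-1}^i}\big),
\]
with $|\gamma_i|\lesssim1/N$. Given $\cF_{l-1}$, the terms are independent. Ordered by $(l,i)$, they are martingale differences.

On $\cG_{l-1}$, Lemma \ref{Ldip} applies to $\zeta_l^i$ with $\Lambda\lesssim1+|\xi_l^i|$, or with $\Lambda\le2$ if $l=0$. The number of labels is polynomial in $1/\delta$, so the largest $\Lambda$ is $\prec1$. Apply Burkholder's inequality in $L^2(\R^2)$ and in $L^2(\Gamma)$, with $q$ arbitrarily large in \eqref{dip}. By Lemma \ref{Lcount},
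\begin{align*}
\|JM_n\|^2&\prec N^{-2}\sum_{l=0}^n\frac{\delta^{-\eta}N}{n-l+1}\lesssim\ell\,\delta^{-\eta}N^{-1},\\
\|SM_n\|_\Gamma^2&\prec N^{-2}\sum_{l=0}^n\frac{\delta^{-\eta}N(l+1)^{-1/2}}{\delta\,(n-l+1)}\lesssim\ell\,V.
\end{align*}

\emph{Step 2: slip of the last increment.} This term has not been smoothed, and a vortex may land very close to $\Gamma$. For $1<q\le2$ we have $\|K_x\|_{L^q(\Gamma)}\lesssim d(x)^{1/q-1}$. So \eqref{Sigma} and \eqref{sq} give $\sfs(\Sigma K_x)\lesssim h^{-1/2}(h/d(x))^{1-1/q}$. Let $p\ge2$. Choose $q=2$ if $d(x)\ge h$, and $1-1/q=1/(2p)$ otherwise. Then
\begin{equation}\label{one}
\sfs(\Sigma K_x)^p\lesssim h^{1-p/2}\,d(x)^{-1/2}(d(x)+h)^{-1/2}.
\end{equation}

Let $Z_i=\sfs\big(\Sigma K_{X_n^i}-\E[\Sigma K_{X_n^i}|\cF_{n-1}]\big)$ and $x=X_{n-1}^i$. We claim that for $n\ge1$, on $\cG_{n-1}$,
\begin{equation}\label{Zp}
\E[Z_i^p|\cF_{n-1}]\lesssim\ell^3\delta^{-1}h^{1-p/2}W(x).
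\end{equation}
Integrating \eqref{one} against the Gaussian law of $X_n^i$ gives the bound $C\ell\delta^{-1}h^{1-p/2}$. This proves \eqref{Zp} if $d(x)\le\delta\ell^2$.

Otherwise, the event $|X_n^i-x|>d(x)/2$ has conditional probability at most $e^{-c\ell^4}$. By the Cauchy--Schwarz inequality and the bound just obtained, it contributes less than any power of $\delta$, whereas $W\ge\delta/2$. Off this event,
\[
\sfs\big(\Sigma(K_{X_n^i}-K_x)\big)\lesssim\|K_{X_n^i}-K_x\|_\Gamma\lesssim|X_n^i-x|\,d(x)^{-3/2}.
\]
The $p$-th moment of the right side is $O(\delta^{-p/2}W(x))$. Since $h\le\delta$, \eqref{Zp} follows.

By \eqref{Zp} and Lemma \ref{Lcount}, for every $p\ge2$,
\[
\1_{\cG_{n-1}}\sum_{i\in\cV_{n-1}}|\gamma_i|^p\,\E[Z_i^p|\cF_{n-1}]\prec(N^2h)^{1-p/2}V\lesssim V^{p/2}.
\]
Here we used $(N^2h)^{-1}\asymp h\delta^2\lesssim V$. The same bound holds for $n=0$, because by \eqref{one} the sum is then at most
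\[
CN^{1-p}\int|\oin(x)|\,\sfs(\Sigma K_x)^p\,\dif x\lesssim\ell\,(N^2h)^{1-p/2}N^{-1}.
\]
Rosenthal's inequality, applied conditionally on $\cF_{n-1}$, now gives $\1_{\cG_{n-1}}\sfs(\Sigma\Xi_n)^2\prec V$.
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mathcal B$ be the event that, for all $n\le T/k$,
\begin{equation}\label{good}
\begin{gathered}
\|JM_n\|\le\delta^{1+\eta},\qquad\1_{\cG_n}\#\cV_n\le\delta^{-2\eta}N,\\
\|SM_n\|_\Gamma+\1_{\cG_{n-1}}\sfs(\Sigma\Xi_n)\le\delta^\eta(n+1)^{-1/2}.
\end{gathered}
\end{equation}
Lemmas \ref{Lcount} and \ref{Lmart}, Markov's inequality and a union bound give $\P(\mathcal B^c)\le C_pk^p$ for every $p$. We show that on $\mathcal B\cap\cG_{n-1}$,
\begin{equation}\label{close}
s_n\le C(n+1)^{-1/2},\qquad E_n\le C\delta\tau_n^{-1/4},
\end{equation}
with $C$ independent of $n$ and $k$. For small $k$ we have $C\le\delta^{-\eta}$, so \eqref{close} implies $\cG_n$. By induction, every $\cG_n$ and \eqref{close} then hold on $\mathcal B$.

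On $\cG_{n-1}$, the second sum in \eqref{Duh} equals $M_n$, and likewise for earlier indices. For $n\ge1$, \eqref{res2} and \eqref{good} give
\[
\|Se_{n-1}\|_\Gamma\lesssim\sum_{l=0}^{n-1}(l+1)^{-1/2}(n-l)^{-5/4}+n^{-1/2}\lesssim n^{-1/2}.
\]
The same bound holds for $\|Su_{n-1}\|_\Gamma$ by Lemmas \ref{LNS} and \ref{Lcons}, for $\|S\lambda_{n-1}\|_\Gamma$ by \eqref{lump}, and for $\|S\cN_{n-1}\|_\Gamma$ by Lemma \ref{Lres}. Insert these bounds in \eqref{slip}, and use \eqref{Sigma} and \eqref{sq} with $q=2$. This proves the bound on $s_n$. For $n=0$ it follows from $\uin\cdot\bt\in L^2(\Gamma)$ and \eqref{good}.

Next, \eqref{lump} gives $\|J\lambda_n\|\lesssim\delta^{1/2}(n+1)^{-1/2}\le\delta\tau_n^{-1/4}$. We also have $k\sum_{l\le n}\tau_{n-l}^{-1/2}\tau_l^{-3/4}\lesssim\tau_n^{-1/4}$, and the same with the two exponents exchanged. So \eqref{Duh}, \eqref{res}, \eqref{semi2} and \eqref{good} yield the Volterra inequality
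\[
E_n\lesssim\delta\tau_n^{-1/4}+k\sum_{l=1}^n\tau_{n-l}^{-1/2}\tau_l^{-1/3}E_{l-1}.
\]
It holds for the earlier indices as well. For $R\ge1$ put $E_*=\max_{l\le n}e^{-R\tau_l}\tau_l^{1/4}E_l$. We use
\[
e^{-R\tau_{n-l}}\le(R\tau_{n-l})^{-1/6},\qquad k\sum_{l\le n}\tau_{n-l}^{-2/3}\tau_l^{-7/12}\lesssim\tau_n^{-1/4}.
\]
This gives $E_*\le C\delta+CR^{-1/6}E_*$ with $C$ independent of $R$. A large fixed $R$ proves \eqref{close}.

It remains to deduce the stated bounds. For $n\ge1$, \eqref{u1} gives $\|u_n-u(t_n)\|\lesssim kt_n^{-3/4}\le\delta t_n^{-1/4}$. Thus $F=w_n-u(t_n)$ satisfies $\|JF\|\lesssim\delta t_n^{-1/4}$. Moreover,
\[
\|\curl F\|_{H^{-3}}+\|\phi_\eps*F\|+\eps\|\phi_\eps*F\|_\infty\lesssim\|JF\|.
\]
Together with \eqref{u2}, this proves \eqref{main1}. By Morrey's inequality and \eqref{u1},
\[
\|\phi_\eps*u(t)-u(t)\|_\infty\lesssim\eps^{1/2}\|\nabla u(t)\|_4\lesssim\eps^{1/2}t^{-1/2}.
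\]
Since $\eps^{1/2}\lesssim\delta/\eps\asymp k^{1/2-\beta}$, \eqref{main2} follows. Finally, \eqref{main3} follows from \eqref{good} if $\eta$ is chosen small in terms of $\kappa$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

Call a field a \emph{swirl} if it has a radial stream function. In the disc, the operators $S$, $\phi_\eps*$ and $\Pi$ preserve swirls, and $\Pi$ acts on them as multiplication by $\1_D$. The datum $z=\uin$ is a swirl with $Az=\alpha^2z$, and $z\cdot\nabla z$ is a gradient. Hence $u(t)=e^{-\alpha^2t}z$.

We first show that, when tested against $z$, the particle system agrees with the linear iteration up to $o(\delta)$. We then bound the error of that iteration from below.

\begin{proof}[Proof of Theorem \ref{T2}]
We work on the event $\mathcal B$ of \eqref{good}, where \eqref{close} holds. All the terms written $o(\delta)$ below have deterministic bounds.

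\emph{Step 1: reduction to the linear iteration.} We have $v_0=z+\Pi\Xi_0$ and $v_{l+1}=Q(v_l+\lambda_l+\cN_l)+\Pi\Xi_{l+1}$. Put $f_l=Q^{n-l}z$, which is a swirl with $\sa(f_l)\le\sa(z)\lesssim1$. Then
\begin{equation}\label{low}
\<w_n,Sz\>=\<Q^{n+1}z,z\>+\<M_n,Sz\>+\sum_{l\le n}\<\lambda_l,Sf_l\>+\sum_{l<n}\<\cN_l,Sf_l\>.
\end{equation}
The martingale term is $O(\delta^{1+\eta})$ by \eqref{good}. By \eqref{lump}, \eqref{close} and \eqref{semi}, the first sum is at most
\[
Ch\sum_{l\le n}\delta\tau_l^{-1/2}\cdot\delta\tau_{n-l}^{-3/4}\lesssim h\tau_n^{-1/4}=o(\delta).
\]

For the second sum we use \eqref{Nform}, where $\Psi$ is now radial. Since $\phi_\eps*u_l$ is a swirl, it is orthogonal to $\nabla\Psi$ at every point. Taylor's formula therefore gives
\[
b_l\cdot Y=b_l'\cdot\nabla\Psi+\Theta,\qquad\Theta=k\int_0^1(1-s)\,(b_l\otimes b_l):\nabla^2\Psi(\cdot+skb_l)\,\dif s.
\]
The field $\omega_l\nabla\Psi$ is a gradient and $b_l'$ is divergence free, so $\int\omega_l\,b_l'\cdot\nabla\Psi=0$. The argument for \eqref{Leib}, with \eqref{b1} in place of \eqref{b2}, gives
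\[
|\<\curl\cU_l,b_l'\cdot\nabla\Psi\>|\lesssim\delta^\eta\tau_l^{-1/4}E_l\lesssim\delta^{1+\eta}\tau_l^{-1/2}.
\]
By \eqref{b2} and \eqref{Pl}, $\delta^j\|\nabla^j\Theta\|\lesssim k\tau_l^{-2/3}$ for $j\le3$. Hence
\[
\Big|\int\Theta\,\dif\mu_l\Big|\lesssim k\tau_l^{-2/3}\big(\|\omega_l\|+\delta^{-1}E_l\big)\lesssim k\tau_l^{-11/12}.
\]
So the second sum in \eqref{low} is $O(\delta^{1+\eta}+k)=o(\delta)$.

Finally, $z\in H^1(\R^2)$ and $u_n$ is a multiple of $z$. Plancherel's theorem gives
\[
\<b_n,z\>-\<w_n,Sz\>=\<u_n+\cU_n,\phi_\eps*z-Sz\>=O(\eps^2+\eps E_n)=o(\delta).
\]
We have shown that
\begin{equation}\label{lin}
\<b_n,z\>=\<Q^{n+1}z,z\>+o(\delta).
\end{equation}

\emph{Step 2: the linear iteration damps too slowly.} Let $\omega_z=\curl z=c_0\alpha\,\mathrm J_0(\alpha|x|)\1_D$. It jumps across $\Gamma$, because $\mathrm J_0(\alpha)\ne0$. For $x\ge0$ we have $x-(1-e^{-x})\ge\frac x2(1-e^{-x})$. Let $G$ be the kernel of $S$. Since $\|\nabla z\|^2=\alpha^2$, Plancherel's theorem gives
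\[
\alpha^2-[z]^2\ge\frac12\<(1-S)\omega_z,\omega_z\>\ge\frac12\int_D\int_{D^c}G(x-y)\,\omega_z(x)^2\,\dif y\,\dif x\ge c_1\delta
\]
for some $c_1>0$. By Jensen's inequality for the spectral measure of $Q$,
\[
\<Q^{n+1}z,z\>\ge\<Qz,z\>^{n+1}=(1-k[z]^2)^{n+1}\ge e^{-\alpha^2t_n}(1+c_1\delta t_n)-Ck.
\]
Combining this with \eqref{lin}, we obtain
\[
\|b_n-u(t_n)\|_{L^2(D)}\ge\<b_n-u(t_n),z\>\ge c_1t_ne^{-\alpha^2t_n}\delta-o(\delta).
\]
Since $t_n\to T$ as $k\to0$, the theorem follows.
\end{proof}

\end{document}
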